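\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\fe}{f^{\mathrm{ev}}}
\newcommand{\fo}{f^{\mathrm{odd}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Billiards in a Nearly Spherical Body]{The Billiard in a Nearly
Spherical Body of $\R^3$ Is Never Ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the billiard in every smooth convex body of $\R^3$ that is
sufficiently $C^k$-close to a ball, and is not itself a ball, has a set of KAM
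tori of positive measure. No genericity, symmetry or non-degeneracy is assumed.
Hence Lazutkin's non-ergodicity theorem extends to dimension three on a full
neighborhood of the ball. The billiard in the ball is degenerate, so part of
the twist has to come from the deformation. We obtain it by averaging near a
resonance adapted to the body, and by a quantitative study of the period
function of an almost even Hamiltonian on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

The billiard in a smooth strictly convex body $\Omega\subset\R^d$ is a
symplectic map $T_\Omega$ of the space of oriented lines that meet the interior
of $\Omega$. It sends each line to its reflection at the exit point. For $d=2$,
Lazutkin \cite{La} proved that every smooth table of positive curvature has a
family of caustics of positive measure. Such a billiard is never ergodic.

Whether the last statement holds for $d\ge3$ is an open problem. In these
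dimensions only ellipsoids have convex caustics (Berger \cite{Be}, Gruber
\cite{Gr}), and orbits can drift towards the boundary \cite{CT}. Grazing orbits
follow the geodesic flow of $\partial\Omega$. This flow can be periodic
\cite{Gu}, and by recent work of Chen and Yang \cite{CY} it can be Bernoulli.
Invariant tori are known under non-degeneracy assumptions, for instance near
suitable closed geodesics of the boundary (Svanidze \cite{Sv}) and near
non-degenerate Liouville tables such as triaxial ellipsoids (Popov and Topalov
\cite{PT}).

To our knowledge the problem was open even for tables arbitrarily close to the
ball of $\R^3$. Every orbit in the ball is planar, so one of the two
frequencies of the billiard map vanishes identically. Degenerate integrable
systems can lose all their invariant tori under arbitrarily small perturbations
\cite{Se}. They can even become ergodic: Katok \cite{Ka} constructed Finsler
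metrics with ergodic geodesic flow in every $C^\infty$-neighborhood of the round
sphere. Arnold's theory of proper degeneracy \cite{Ar} treats a fixed
deformation whose average is non-degenerate, for amplitudes below a threshold
that depends on the deformation. It does not give a neighborhood of the ball.
For bodies of constant width, for example, the first order average is constant.

We settle the problem near the ball of $\R^3$, and show that there is no
billiard counterpart of Katok's examples there. A \emph{KAM torus} of $T_\Omega$
is an invariant, $C^1$-embedded Lagrangian $2$-torus on which $T_\Omega$ is
conjugate to a Diophantine translation. Let $d(\Omega)$ be the Hausdorff
distance from $\Omega$ to the set of all balls.

\begin{Theorem}\label{main}
There exist an integer $k$ and a number $\delta>0$ with the following property.
Let $\Omega\subset\R^3$ be a convex body with support function $1+f$, where
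$f\in C^\infty(S^2)$ and $\|f\|_{C^k}<\delta$. If $\Omega$ is not a ball, then
$T_\Omega$ has a family of KAM tori whose union has Liouville measure at least
$d(\Omega)^{26}$. These tori consist of lines whose distance from the origin
lies in the interval $(2/5,9/10)$.
\end{Theorem}

\begin{Corollary}\label{nonerg}
The ball of $\R^3$ has a $C^k$-neighborhood in which no smooth convex body has
an ergodic billiard map or an ergodic billiard flow.
\end{Corollary}

For centrally symmetric bodies the tori can be placed at any prescribed angle of
incidence.

\begin{Theorem}\label{symm}
Let $0<I_-<I_+<1$. For bodies with $\Omega=-\Omega$, Theorem \ref{main} holds
with $(I_-,I_+)$ in place of $(2/5,9/10)$, and with $k$ and $\delta$ depending
on $I_\pm$.
\end{Theorem}

The exponent $26$ is not meant to be sharp. We do not decide the ergodicity
problem for bodies far from the ball, or for $d\ge4$.

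The proof reduces the billiard to a slow precession of the plane of the orbit,
governed by a Hamiltonian $W$ on the sphere of oriented planes. Two things could
go wrong: $W$ could be constant, or its flow could have no twist. We exclude the
first possibility by working close to a resonance of order $q$, where $q$
depends on the body. There $W$ contains the squared modulus of the $q$-th
Fourier coefficient of $f$ along great circles, and this coefficient must vanish
on some great circle. We exclude the second by observing that $W$ is almost
even, which forces its level curves to run into a saddle. Interpolation
inequalities make both arguments quantitative, with losses smaller than any
power of the size of $f$. Averaging to high order then leaves a remainder to
which a KAM theorem applies.

Section \ref{setup} presents the billiard as a periodic perturbation of an
integrable Hamiltonian. Section \ref{averaging} contains the normal form. In
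Section \ref{kamsec} we state the KAM theorem and verify its twist condition.
Theorem \ref{main} and its corollary are proved in Section \ref{proofsec}, and
Theorem \ref{symm} in Section \ref{symsec}. Two proofs are postponed to Section
\ref{tech}.

\section{The Billiard Problem for a Small Deformation}\label{setup}

We write an oriented line as $p+\R u$, with $|u|=1$ and $p\cdot u=0$. The
symplectic form is $\omega=d\lambda$, where $\lambda=p\cdot du$. Our conventions
are $i_{X_F}\omega=-dF$ and $\{G,F\}=X_FG$. For $p\ne0$ put
\[
 I=|p|,\qquad e=p/I,\qquad n=u\times e,\qquad R=(u,e,n)\in SO(3).
\]
Then $\lambda=I\alpha$, where $\alpha=e\cdot du$. The function $I$ generates the
circle action
\[
 \rho^\theta(u,e,n)=(u\cos\theta+e\sin\theta,\,-u\sin\theta+e\cos\theta,\,n),
\]
whose generator we call $\partial_\theta$. We have $\alpha(\partial_\theta)=1$
and $d\alpha=n^*\sigma$, where $\sigma$ is the area form of $S^2$ for one of its
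orientations. Since $\omega=dI\wedge\alpha+I\,d\alpha$,
\begin{equation}\label{bracket}
 \{G,F\}=\partial_\theta G\,\partial_IF-\partial_IG\,\partial_\theta F
 +I^{-1}\{G,F\}_\perp .
\end{equation}
Here $\{\cdot,\cdot\}_\perp$ is given by a fixed bivector on $SO(3)$, which
inverts $d\alpha$ on $\ker\alpha$.

Let $T_0$ be the billiard map of the unit ball, and write $I=\cos\varphi$ with
$0<\varphi<\pi/2$. The exit point is $e\cos\varphi+u\sin\varphi$, and $T_0$ acts
as $\rho^{-2\varphi}$. So $T_0$ is the time-one map of a Hamiltonian $h_0(I)$
with
\begin{equation}\label{hzero}
 h_0'(I)=-2\arccos I,\qquad h_0''(I)=2/\sin\varphi .
\end{equation}

Our theorems will be proved by contradiction, so we work with a \emph{sequence}
of bodies $\Omega_\nu$, none of them a ball, whose support functions $1+f_\nu$
tend to $1$ in $C^\infty$. After translations and dilations tending to the
identity, we may assume that $f_\nu$ has no spherical harmonics of degree $0$ or
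$1$. We still have $f_\nu\ne0$. From now on the index $\nu$ is omitted. Let
$\fe$ and $\fo$ be the even and odd parts of $f$, and put
\begin{equation}\label{kappa}
 \kappa=\|f\|_{L^2}^{1/5},\qquad \mu=\max\{\kappa^6,\|\fe\|_{L^2}\}.
\end{equation}
All $L^2$-norms refer to probability measures. Thus $\kappa\to0$ and
$\kappa^6\le\mu\le\kappa^5$.

For two sequences of non-negative numbers we write $a\preceq b$, or
$b\succeq a$, if
\[
 \text{for every }\eta>0,\qquad a\le\kappa^{-\eta}b
 \quad\text{for all sufficiently large }\nu .
\]
All statements below are made for sufficiently large $\nu$.

\begin{Lemma}\label{interp}
For every $r$ we have $\|f\|_{C^r}\preceq\kappa^5$ and $\|\fe\|_{C^r}\preceq\mu$.
\end{Lemma}

\begin{proof}
For $l>r+2$, Sobolev embedding and interpolation give
\[
 \|g\|_{C^r}\le C_r\|g\|_{L^2}^{1-(r+2)/l}\|g\|_{H^l}^{(r+2)/l}.
\]
For $g=f$ and $g=\fe$ the last factor is bounded along the sequence, and $l$ is
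arbitrary.
\end{proof}

Interpolation is used in a similar way in the work of Avila, De Simoi and
Kaloshin \cite{ADK} on planar billiards. The next lemma rests on the known fact
that the support function generates the billiard map; see \cite{Bi}.

\begin{Lemma}\label{susp}
Let $I$ range over a fixed compact subinterval of $(0,1)$. Then $T_\Omega$ is
the time-one map of a smooth Hamiltonian $h_0(I)+P(t,I,R)$ of period $1$ in $t$.
For $0\le t\le1$,
\begin{equation}\label{P}
 P=\beta'(t)\,G\bigl(I,\rho^{-th_0'(I)}R\bigr)+P_2,\qquad
 G(I,R)=2\sin\varphi\;f(e\cos\varphi+u\sin\varphi),
\end{equation}
and $\|P_2\|_{C^r}\preceq\kappa^{10}$ for every $r$. Here
$\beta:[0,1]\to[0,1]$ is a fixed smooth function, equal to $0$ near $0$ and to
$1$ near $1$.
\end{Lemma}

\begin{proof}
Extend $f$ to a positively homogeneous function of degree one on $\R^3$. For
$0\le\tau\le1$ let $T_\tau(u,p)=(u',p')$ be the billiard map of the body with
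support function $S_\tau(v)=|v|+\tau f(v)$. Our lines meet the unit sphere
uniformly transversally. By the implicit function theorem and Lemma
\ref{interp}, the $C^r$-distance from $T_\tau$ to $T_0$, derivatives in $\tau$
included, is $\preceq\kappa^5$ for every $r$.

The vector $u-u'$ is an outer normal at the point of reflection $x$, so
$x=\nabla S_\tau(u-u')$. Since $p\cdot du=x\cdot du$ and
$p'\cdot du'=x\cdot du'$,
\[
 T_\tau^*\lambda-\lambda=-d\,[S_\tau(u-u')].
\]
Define $X_\tau$ by $\partial_\tau T_\tau=X_\tau\circ T_\tau$, and differentiate
this identity in $\tau$. Cartan's formula and the relation
$\lambda(X_\tau)\circ T_\tau=x\cdot\partial_\tau u'$ give
\[
 T_\tau^*(i_{X_\tau}\omega)=-d\,[f(u-u')].
\]
Hence the isotopy $\psi_\tau=T_0^{-1}\circ T_\tau$ is generated by
$G_\tau=f(u-u')\circ\psi_\tau^{-1}$. We have $G_0=G$, and
$\|G_\tau-G\|_{C^r}\preceq\kappa^{10}$, again with derivatives in $\tau$
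included.

Let $\phi^t$ be the flow of $h_0$. The path $\phi^t\circ\psi_{\beta(t)}$ joins
the identity to $T_\Omega$. It is generated by
$h_0+\beta'(t)\,G_{\beta(t)}\circ\phi^{-t}$, which extends to a smooth periodic
function of $t$.
\end{proof}

Let $A$ be the variable conjugate to $t\in\R/\Z$. We shall study the autonomous
Hamiltonian
\[
 \HH=A+h_0(I)+P(t,I,R)
\]
for the form $dA\wedge dt+\omega$. Its averages involve the Fourier coefficients
of $f$ along great circles,
\[
 F_k(R)=\frac1{2\pi}\int_0^{2\pi}f(u\cos\theta+e\sin\theta)\,
 \exp(-ik\theta)\,d\theta .
\]
They satisfy $F_k\circ\rho^\theta=\exp(ik\theta)F_k$. The Funk transform $F_0$
and the moduli $|F_k|$ depend only on $n$, and they are even functions of $n$.
For even $k$ the coefficient $F_k$ depends only on $\fe$, and for odd $k$ only
on $\fo$. We write $\osc=\max-\min$.

\begin{Lemma}\label{funk}
If $\|\fe\|_{L^2}\ge\kappa^6$ along the sequence, then $\osc F_0\succeq\mu$. If
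$\|\fe\|_{L^2}<\kappa^6$ along the sequence, then $\max|F_3|\succeq\kappa^5$.
\end{Lemma}

\begin{proof}
See Section \ref{tech}.
\end{proof}

\section{The Averaging Procedure}\label{averaging}

By a \emph{resonance} we mean a fraction $m/q\in(0,1/2)$ in lowest terms,
possibly depending on $\nu$, which stays in a compact subset of $(0,1/2)$ and
satisfies $q\preceq1$. Given a resonance, put
\[
 \varphi_0=\pi m/q,\qquad I_0=\cos\varphi_0,\qquad
 \varpi=h_0'(I_0)=-2\pi m/q .
\]
We work in the thin layer
\begin{equation}\label{layer}
 I=I_0+\kappa^2s,\qquad \tfrac12\le s\le3 .
\end{equation}
For a function $F$ that does not depend on $A$, the notation $F=O(a)$ means
that, for every $r$, its $C^r$-norm \emph{in the variables $(t,s,R)$} is
$\preceq a$.

We call a change of variables \emph{admissible} if it is a finite composition of
time-one maps of Hamiltonians $\chi(t,I,R)$. Such a map preserves $t$. For each
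$t$ it acts on the space of lines by a symplectic embedding that does not depend
on $A$.

\begin{Theorem}\label{normal}
Fix an integer $b\ge7$. After passing to a subsequence, there are a resonance
with $1/2\le I_0\le\sqrt3/2$, a number $s_*\in\{1,2\}$, and an admissible change
of variables $\Psi$ from $\{3/4\le s\le5/2\}$ into the layer \eqref{layer}, such
that
\[
 \HH\circ\Psi=A+h_0(I)+\mu W(s,n)+O(\kappa^b),
\]
where
\begin{equation}\label{W}
 W=O(1),\qquad \osc W(s_*,\cdot)\succeq1,\qquad
 \max|W(s,n)-W(s,-n)|\preceq\kappa .
\end{equation}
\end{Theorem}

We first average near an arbitrary resonance, and choose the resonance
afterwards.

\begin{Lemma}\label{avg}
For every resonance and every integer $b\ge7$ there is an admissible change of
variables $\Psi$, defined on $\{3/4\le s\le5/2\}$, such that
\[
 \HH\circ\Psi=A+h_0(I)+M(s,n)+O(\kappa^b),
\]
where
\begin{equation}\label{M}
 M=2\sin\varphi_0\,F_0(n)+\frac{2\sin^3\varphi_0}{\kappa^4s^2}\,S(n)
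 +O(\kappa^7),\qquad S=\sum_{j\ge1}|F_{jq}|^2 .
\end{equation}
\end{Lemma}

The first term in \eqref{M} is familiar from geodesic flows on deformed spheres
\cite{Gu,Si}. The second term will detect the odd part of $f$.

\begin{proof}
Write $A+h_0=Z+h$, with $Z=A+\varpi I$ and $h=h_0-\varpi I$. Choose the additive
constant in $h_0$ so that $h(I_0)=0$. Primes denote derivatives in $I$. By
\eqref{hzero} and \eqref{layer},
\[
 h=O(\kappa^4),\qquad 1/h'=O(\kappa^{-2}).
\]
If $\chi$ does not depend on $A$, then $\{Z,\chi\}=-D\chi$, where
$D=\partial_t+\varpi\partial_\theta$. The flow of $D$ is isometric, has period
$q$, and commutes with $\rho^\theta$.

By \eqref{bracket},
\begin{equation}\label{orders}
 \{O(\kappa^a),O(\kappa^c)\}=O(\kappa^{a+c-2}).
\end{equation}
If $\chi=O(\kappa^c)$ with $c\ge3$, its vector field in the variables $(s,R)$
tends to zero in every $C^r$-norm. Its time-one map $\phi_\chi$ is then defined
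after an arbitrarily small fixed reduction of the interval of $s$, and
composition with its flow preserves our estimates. So we can expand
$\HH\circ\phi_\chi$ by Taylor's formula, with a remainder of the order of the
first omitted bracket.

Suppose that the Hamiltonian has the form $Z+h+M+P$, with $M=M(s,n)=O(\kappa^5)$
and $P=O(\kappa^a)$, where $a\ge5$. Initially $M=0$ and $a=5$. We raise $a$ by
one in two steps.

\smallskip
\emph{Step 1: averaging along $D$.} Let $[P]$ be the mean of $P$ along the flow
of $D$, and put
\[
 \chi=\frac1q\int_0^q\tau\,(P-[P])\circ\exp(\tau D)\,d\tau .
\]
Then $D\chi=P-[P]$, and $\chi=O(\kappa^a)$ because $q\preceq1$. By
\eqref{orders}, composition with $\phi_\chi$ turns the Hamiltonian into
\begin{equation}\label{half}
 Z+h+M+V+O(\kappa^{a+2}).
\end{equation}
Here $V$ may be $[P]$, or any function with $DV=0$ and
$V=[P]+O(\kappa^{a+2})$.

\smallskip
\emph{Step 2: averaging along $\partial_\theta$.} Let $\bar V$ be the mean of
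$V$ in $\theta$. It is annihilated by $D$ and by $\partial_\theta$, so it depends
only on $(s,n)$. Put $\tilde V=V-\bar V$, let $U$ be the solution of
$\partial_\theta U=\tilde V$ with mean zero in $\theta$, and put
$\chi=U/h'=O(\kappa^{a-2})$. Then
\[
 \{Z,\chi\}=0,\qquad \{h,\chi\}=-\tilde V .
\]
By \eqref{orders}, each bracket with $\chi$ gains a factor $\kappa^{a-4}$. Hence
composition with $\phi_\chi$ turns \eqref{half} into
\[
 Z+h+(M+\bar V)+O(\kappa^{a+1}).
\]

After finitely many rounds the remainder is $O(\kappa^b)$. To obtain \eqref{M}
we examine the first two rounds. Replacing $I$ by $I_0$ in \eqref{P} produces an
error $O(\kappa^7)$. Since $\int_0^1\beta'=1$, in the first round we may take
\begin{align*}
 V(t,R)&=\frac1q\sum_{j=0}^{q-1}G\bigl(I_0,\rho^{\varpi(j-t)}R\bigr)\\
 &=2\sin\varphi_0\sum_{k\in q\Z}F_k(R)\,
 \exp\bigl(ik(\tfrac\pi2-\varphi_0-\varpi t)\bigr).
\end{align*}
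Thus $\bar V=2\sin\varphi_0\,F_0$, and the mean of $\tilde V^2$ in $\theta$ is
$8\sin^2\varphi_0\,S$. Keeping one more order in Step 2, we obtain the
Hamiltonian
\[
 Z+h+\bar V+\{\bar V,\chi\}+\tfrac12\{\tilde V,\chi\}+O(\kappa^7).
\]
The functions $V$ and $U$ do not depend on $I$, and the brackets
$\{\cdot,\cdot\}_\perp$ that occur here are $O(\kappa^8)$. So the remainder
after the first round is
\[
 \tfrac12\,\partial_\theta\tilde V\;U\,(1/h')'+O(\kappa^7).
\]
The second round adds to $M$ the mean of this remainder in $t$ and $\theta$.
After an integration by parts, the mean of its main term is
\[
 4\sin^2\varphi_0\,S\,\frac{h''}{(h')^2}
 =\frac{2\sin^3\varphi_0}{\kappa^4s^2}\,S+O(\kappa^8).
\]
The later rounds change $M$ by $O(\kappa^7)$.
\end{proof}

\begin{Lemma}\label{choice}
Suppose that $\|\fe\|_{L^2}<\kappa^6$ along the sequence. Then there is a
resonance with $1/6<m/q\le1/3$ for which $\osc S\succeq\kappa^{10}$.
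\end{Lemma}

\begin{proof}
Put $c_k=\max|F_k|$. Integration by parts gives $k^3c_k\le C\|f\|_{C^3}$. Let
$q$ maximize $k^2c_k$ among the odd integers $k\ge3$. By Lemmas \ref{interp} and
\ref{funk},
\[
 q^2c_q\ge9c_3\succeq\kappa^5,\qquad q^3c_q\preceq\kappa^5 .
\]
Therefore $q\preceq1$ and $c_q\succeq\kappa^5$. Let $m$ be the largest of the
numbers $1,2,4,\dots$ that does not exceed $q/3$. It is prime to $q$, and
$1/6<m/q\le1/3$.

The function $F_q$ has a zero. Otherwise $F_q/|F_q|$ would be a map from $SO(3)$
to the circle of degree $q$ on each orbit of $\rho^\theta$, which is impossible
because $\pi_1(SO(3))$ is finite.

We estimate $S$ at such a zero. For odd $j\ge3$ we have $c_{jq}\le c_q/j^2$. The
terms with even $j$ add up to at most $\max|\fe|^2\preceq\kappa^{12}$, by
Parseval's identity. Hence
\[
 \min S\le c_q^2\sum_{j\ge3}j^{-4}+\max|\fe|^2\le\tfrac12c_q^2 .
\]
Since $\max S\ge c_q^2$, the lemma follows.
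\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Pass to a subsequence on which one of the two hypotheses of Lemma \ref{funk}
holds. If $\|\fe\|_{L^2}\ge\kappa^6$, take $m/q=1/3$. Otherwise take the
resonance of Lemma \ref{choice}. Apply Lemma \ref{avg} and put $W=M/\mu$.

We have $F_0=O(\mu)$, $S=O(\kappa^{10})$ and $\mu\ge\kappa^6$, and both $F_0$
and $S$ are even. This gives the first and third assertions in \eqref{W}. By
\eqref{M},
\begin{align}
 4M(2,\cdot)-M(1,\cdot)&=6\sin\varphi_0\,F_0+O(\kappa^7),\label{comb1}\\
 M(1,\cdot)-M(2,\cdot)&=\tfrac32\sin^3\varphi_0\,\kappa^{-4}S+O(\kappa^7).
 \label{comb2}
\end{align}
In the first case the oscillation of \eqref{comb1} is $\succeq\mu$, by Lemma
\ref{funk}. In the second case the oscillation of \eqref{comb2} is
$\succeq\kappa^6=\mu$, by Lemma \ref{choice}. It remains to choose
$s_*\in\{1,2\}$ so that $\osc M(s_*,\cdot)$ is largest.
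\end{proof}

\section{The KAM Theorem}\label{kamsec}

The twist of our normal form tends to zero along the sequence. We therefore need
a KAM theorem whose constants depend polynomially on the twist. Let
$\T=\R/2\pi\Z$. A vector $v\in\R^3$ is \emph{$\eta$-Diophantine} if
$|v\cdot k|\ge\eta|k|_1^{-3}$ for all $k\in\Z^3\setminus\{0\}$.

For a Hamiltonian on $\mathcal D\times\T^3$, a KAM torus is an invariant
Lagrangian graph over $\T^3$ with a $C^1$ parametrization, homotopic to the
standard one, in which the flow is linear with Diophantine frequency. The next
statement follows from Parts I and II of the main theorem of \cite{Ko}, with
$d=3$, $\tau=3$ and $l=10$.

\begin{Theorem}[Koudjinan]\label{kam}
There are positive constants $c_0,a_0,C_0$ with the following property. Let
$\mathcal D\subset\R^3$ be a ball of radius $r\le1$, and let $L\ge1$. Consider a
Hamiltonian $K(y)+Q(y,x)$ on $\mathcal D\times\T^3$ such that
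$\|K\|_{C^{10}}\le L$ and $\|(\Hess K)^{-1}\|\le L$ on $\mathcal D$. Suppose
that
\[
 0<\eta\le\min\{c_0,r/6\},\qquad \|Q\|_{C^{10}}\le c_0L^{-a_0}\eta^{10}.
\]
Then there is a union of KAM tori whose complement in $\mathcal D\times\T^3$ has
measure at most
\[
 C_0\Bigl(\eta^{1/2}+\meas\{y\in\mathcal D:\ \nabla K(y)
 \text{ is not $\eta$-Diophantine}\}\Bigr).
\]
\end{Theorem}

\begin{Corollary}\label{kamcor}
There is an integer $a_1$ such that the following holds for all sufficiently
large $L$. Let $\mathcal D$ have radius $L^{-3}$, let $K$ be as above, and let
$\|Q\|_{C^{10}}\le L^{-a_1}$. Then KAM tori fill at least half of
$\mathcal D\times\T^3$.
\end{Corollary}

\begin{proof}
Take $\eta=L^{-20}$ and $a_1>a_0+200$. On $\mathcal D$ the Hessian of $K$ varies
by at most $CL^{-2}$. Hence $\nabla K$ is injective, its Jacobian has modulus at
least $L^{-3}/C$, and its image lies in a ball of radius $1$. In such a ball the
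vectors that are not $\eta$-Diophantine have measure at most
$C\eta\sum_{k\ne0}|k|^{-4}\le C'\eta$. So the complement of the tori has measure
at most $C''L^{-10}$, whereas $\mathcal D$ has measure $\frac43\pi L^{-9}$.
\end{proof}

\subsection{The twist condition}
Let $w$ be a smooth function on $S^2$. A component $\gamma$ of a level set of
$w$ on which $\nabla w\ne0$ is a closed orbit of the Hamiltonian flow of $w$
with respect to $\sigma$. It belongs to a smooth family of closed orbits
$\gamma_E\subset\{w=E\}$, with periods
\[
 \Pi(E)=\oint_{\gamma_E}\frac{d\ell}{|\nabla w|}.
\]
A linear function has constant period. The next lemma says that an almost even
function cannot, and gives polynomial bounds.

\begin{Lemma}\label{twist}
There are constants $c$ and $\Lambda_0$ with the following property. Let
$w\in C^\infty(S^2)$ and $\Lambda\ge\Lambda_0$ satisfy
\[
 \osc w=1,\qquad \|w\|_{C^6}\le\Lambda,\qquad
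 \max|w(n)-w(-n)|\le\tfrac1{10}.
\]
Then $w$ has a closed orbit on which
\[
 |\nabla w|\ge\Lambda^{-c},\qquad \Pi\le40,\qquad |\Pi'|\ge1 .
\]
\end{Lemma}

\begin{proof}
See Section \ref{tech}.
\end{proof}

We now pass from this twist on the sphere to the non-degeneracy of the normal
form.

\begin{Lemma}\label{aa}
Let $W$ satisfy \eqref{W}. Then an open subset of $\{3/4<s<5/2\}$ carries
coordinates $(I,J,x_1,x_2)\in\mathcal B\times\T^2$, where $\mathcal B$ is a disc
of radius $\kappa^3$, with the following properties.
\begin{enumerate}
\item $\omega=dI\wedge dx_1+dJ\wedge dx_2$.
\item The map $(I,J,x_1,x_2)\mapsto(s,R)$ has $C^r$-norm $\preceq\kappa^{-4r}$
for every $r$.
\item The function $N=h_0+\mu W$ depends only on $(I,J)$. Its $C^2$-norm is
bounded, $\|N\|_{C^r}\preceq\kappa^{-2r}$ for every $r$, and
$\inf_{\mathcal B}|\det\Hess N|\succeq\kappa^6$.
\end{enumerate}
\end{Lemma}

\begin{proof}
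In this proof a map is called \emph{tame} if each of its $C^r$-norms is
$\preceq1$. Apply Lemma \ref{twist} to $w=W(s_*,\cdot)/\osc W(s_*,\cdot)$, with
$\Lambda\preceq1$. We obtain a closed orbit $\gamma$ of $W(s_*,\cdot)$, at a
level $E_*$, on which
\[
 |\nabla W|\succeq1,\qquad \Pi\preceq1,\qquad |\partial_E\Pi|\succeq1 .
\]
Its length is $\preceq1$ and its arc length parametrization is tame. In
particular its curvature is $\preceq1$, so its length and its period are also
$\succeq1$.

In a disc of radius $\succeq1$ about any point of $\gamma$, the level set is a
single, nearly straight arc. So $\gamma$ has an embedded tubular neighborhood of
width $\succeq1$. For $|s-s_*|,|E-E_*|\le\kappa^{1/2}$, the implicit function
theorem gives a level curve $W(s,\cdot)=E$ which is a normal graph over
$\gamma$, tame in all variables. The time along this curve, counted from a fixed
normal to $\gamma$, is the integral of $d\ell/|\nabla W|$. It is a tame function
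whose derivative along the curve is $\succeq1$.

Let $\psi\in\T$ be this time multiplied by $2\pi/\Pi(s,E)$. We obtain a tame
parametrization $n=n(s,E,\psi)$, and for fixed $s$,
\[
 \sigma=\frac{\Pi}{2\pi}\,dE\wedge d\psi .
\]
Since $\Pi$ is tame, the bounds $\Pi\succeq1$ and $|\partial_E\Pi|\succeq1$ hold
uniformly in this range of $(s,E)$.

Lift $n$ to a tame map $\Gamma(s,E,\psi)\in SO(3)$ by taking
$u=\nabla W/|\nabla W|$ and $e=n\times u$. Define
\[
 j(s,E)=\frac1{2\pi}\oint\Gamma^*\alpha,
\]
where the integral is taken over $\psi$. Stokes' theorem gives
$\partial_Ej=\Pi/2\pi$. For fixed $s$, the form $\Gamma^*\alpha-j\,d\psi$ is
closed and has zero period. Integrating it, we find tame functions $g_1,g_2$ of
$(s,E,\psi)$ such that
\[
 \Gamma^*\alpha=j\,d\psi+dg_1+g_2\,ds .
\]
Write $R=\rho^\theta\Gamma(s,E,\psi)$. Then
\[
 \lambda=I\,d(\theta+g_1)+Ij\,d\psi+\kappa^{-2}Ig_2\,dI .
\]
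Hence (1) holds with
\[
 J=Ij(s,E),\qquad x_1=\theta+g_1-\kappa^{-2}Ig_2,\qquad x_2=\psi .
\]

Let $E=\mathcal E(s,j)$ be the inverse of $j(s,\cdot)$. It is tame. Let
$\mathcal B$ be the disc of radius $\kappa^3$ about the point $(I,J)$ that
corresponds to $(s_*,E_*)$. On $\mathcal B$ we have $|s-s_*|\le\kappa$ and
$|E-E_*|\preceq\kappa$, so the coordinates are defined there. Assertion (2)
follows from the formulas above and from $ds/dI=\kappa^{-2}$.

Finally, $N=h_0(I)+\mu\,\mathcal E(s,J/I)$. Since $\mu\le\kappa^5$, this gives
the upper bounds in (3). We have
$\partial_j^2\mathcal E=-4\pi^2\Pi^{-3}\partial_E\Pi$. Therefore, uniformly on
$\mathcal B$,
\[
 |N_{II}-h_0''|\preceq\mu\kappa^{-4}\le\kappa,\qquad
 N_{IJ}^2\preceq\mu^2\kappa^{-4}\le\mu\kappa,\qquad
 |N_{JJ}|\succeq\mu .
\]
As $h_0''\ge2$, it follows that $|\det\Hess N|\succeq\mu\ge\kappa^6$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}

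\begin{proof}
Suppose that the theorem is false. Then for every $\nu$ there is a body
$\Omega_\nu$, not a ball, with $\|f_\nu\|_{C^\nu}<1/\nu$, for which the
conclusion fails. Normalize this sequence as in Section \ref{setup}. Let $a_1$
be the constant of Corollary \ref{kamcor}. Apply Theorem \ref{normal} with
$b=21a_1+41$, and then Lemma \ref{aa}.

Put $x_0=2\pi t$, $y_0=A/2\pi$ and $y=(y_0,I,J)$. The Hamiltonian becomes
\[
 K_0(y)+Q_0(I,J,x),\qquad K_0=2\pi y_0+N(I,J),\qquad
 \|Q_0\|_{C^r}\preceq\kappa^{b-4r}.
\]
Since $K_0$ is linear in $y_0$, we consider the exponential of the Hamiltonian.
It equals $K+Q$, where
\[
 K=\exp K_0,\qquad Q=K\,(\exp Q_0-1).
\]
This only multiplies the vector field by a constant on each energy level. From
$\Hess K=K\,(\Hess K_0+\nabla K_0\nabla K_0^{\mathsf T})$ we get
\[
 \det\Hess K=4\pi^2K^3\det\Hess N .
\]

Put $L=\kappa^{-21}$. Let $\mathcal D$ be the ball of radius
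$L^{-3}=\kappa^{63}$ whose center lies over the center of $\mathcal B$ and
satisfies $K_0=0$. By Lemma \ref{aa}, on this ball
\[
 \|K\|_{C^{10}}\preceq\kappa^{-20},\qquad
 \|(\Hess K)^{-1}\|\preceq\kappa^{-6},\qquad
 \|Q\|_{C^{10}}\preceq\kappa^{b-40}=\kappa L^{-a_1}.
\]
Corollary \ref{kamcor} applies for large $\nu$. It gives a union $\mathcal K$ of
KAM tori that fills at least half of $\mathcal D\times\T^3$. Each torus has a
dense orbit, so it lies in an energy level and is also a KAM torus of $K_0+Q_0$.

Take one of these tori, with linearizing coordinates $(\xi_0,\xi_1,\xi_2)$ and
frequency $(v_0,v_1,v_2)$. The difference $x_0-\xi_0$ lifts to a real function
on the torus, and its derivative along the flow is constant. Hence $x_0-\xi_0$
is constant. The section $x_0=0$ is therefore a $2$-torus on which the return
map is the Diophantine translation by $2\pi(v_1,v_2)/v_0$.

This section is a graph over $(x_1,x_2)$. After forgetting $y_0$, it becomes an
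embedded Lagrangian torus, invariant under the time-one map of the periodic
Hamiltonian $N+Q_0$. By Lemma \ref{susp}, the map $\Psi$ at $t=0$ carries it to
a KAM torus of $T_\Omega$ in the layer \eqref{layer}.

The flow of $K_0+Q_0$ preserves volume and moves $x_0$ at constant speed. So all
sections of $\mathcal K$ by $x_0=\mathrm{const}$ have the same measure, which is
at least a constant times $\kappa^{189}$. The variable $y_0$ ranges over an
interval of length $2\kappa^{63}$. Hence the KAM tori of $T_\Omega$ that we have
found have total measure at least a constant times $\kappa^{126}$.

On the other hand $d(\Omega)\le\max|f|\preceq\kappa^5$, so
$d(\Omega)^{26}\preceq\kappa^{130}$. Our tori lie in
$1/2\le I\le\sqrt3/2+3\kappa^2$, and the normalizing similarities tend to the
identity. Thus the original body $\Omega_\nu$ satisfies the conclusion of the
theorem for some large $\nu$. This is a contradiction.
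\end{proof}

\begin{proof}[Proof of Corollary \ref{nonerg}]
For a ball, the distance from a line to the center is a first integral. For any
other body in the neighborhood, the tori of Theorem \ref{main} form an invariant
set of positive measure. Its complement contains all lines at distance less than
$2/5$ from the origin, so it also has positive measure. The billiard flow is a
suspension of the billiard map, so it is not ergodic either.
\end{proof}

\section{The Centrally Symmetric Case}\label{symsec}

The resonance had to be adapted to the body only in order to detect the odd part
of $f$. For symmetric bodies we are free to choose it.

\begin{proof}[Proof of Theorem \ref{symm}]
Fix a fraction $m/q\in(0,1/2)$ with $I_-<\cos(\pi m/q)<I_+$, and consider a
sequence of symmetric bodies as in Section \ref{proofsec}. Now $f=\fe$, so
$\mu=\kappa^5$ and the first case of Lemma \ref{funk} holds. Lemma \ref{avg} and
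\eqref{comb1} give the normal form of Theorem \ref{normal}, including \eqref{W},
at this fixed resonance. The arguments of Sections \ref{kamsec} and
\ref{proofsec} then produce the required tori in the layer \eqref{layer}. For
large $\nu$ this layer stays in a compact subset of $\{I_-<I<I_+\}$.
\end{proof}

\section{Technical Proofs}\label{tech}

\begin{proof}[Proof of Lemma \ref{funk}]
In the first case put $g=\fe$ and $k=0$. In the second put $g=\fo$ and $k=3$. In
both cases the expansion $g=\sum g_l$ in spherical harmonics contains only
degrees $l\ge k$ with $l\equiv k\pmod2$.

Averaging over circles of radius $\theta$ multiplies $g_l$ by the Legendre
polynomial $P_l(\cos\theta)$. Hence
\[
 \int_{SO(3)}g(u)\,g(u\cos\theta+e\sin\theta)\,dR
 =\sum_lP_l(\cos\theta)\,\|g_l\|_{L^2}^2 .
\]
The $k$-th Fourier coefficient of the left side is $\|F_k\|_{L^2}^2$. On the
right we use the classical formula
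\[
 P_l(\cos\theta)=\sum_{j=0}^lb_jb_{l-j}\exp\bigl(i(l-2j)\theta\bigr),\qquad
 b_j=4^{-j}\binom{2j}{j}\ge\frac1{2\sqrt{j+1}} .
\]
It follows that
\[
 \|F_k\|_{L^2}^2\ge\sum_l\frac{\|g_l\|_{L^2}^2}{4(l+1)} .
\]
By the Cauchy--Schwarz inequality,
$\|g\|_{L^2}^2\le C\|F_k\|_{L^2}\|g\|_{H^1}$.

In the first case $\|g\|_{L^2}=\mu$ and $\|g\|_{H^1}\preceq\mu$. Since $F_0$ has
mean zero, $\osc F_0\ge\|F_0\|_{L^2}\succeq\mu$. In the second case
$\|g\|_{L^2}\ge\kappa^5/2$ and $\|g\|_{H^1}\preceq\kappa^5$, so
$\max|F_3|\succeq\kappa^5$.
\end{proof}

The next proof begins with a simple case of Yomdin's quantitative Sard theorem
\cite{Yo}. The divergence of the period at a saddle is a classical source of
twist; it is used for magnetic flows in \cite{AB}. Here we must obtain
polynomial bounds without assuming that $w$ is a Morse function.

\begin{proof}[Proof of Lemma \ref{twist}]
The letter $C$ denotes absolute constants. They do not depend on the exponent
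$c\ge7$, which is chosen in Step 4. We assume throughout that $\Lambda$ is large.

\smallskip
\emph{Step 1: a family of closed orbits.} Using finitely many fixed charts,
cover $S^2$ by at most $Cr^{-2}$ squares of side $r=\Lambda^{-2}$. Suppose that
$|\nabla w|\le\Lambda^{-3}=\Lambda r^2$ at two points of one square. Restrict $w$
to the segment between them, parametrized by $[0,1]$. Its first derivative at
both ends, and its third derivative everywhere, are at most $C\Lambda r^3$ in
modulus. So the two values of $w$ differ by at most $C\Lambda r^3$.

It follows that the image under $w$ of $\{|\nabla w|\le\Lambda^{-3}\}$ has
measure at most $C\Lambda r\le1/2$. By the coarea formula,
\[
 \int\Bigl(\int_{w=E}\frac{d\ell}{|\nabla w|}\Bigr)dE\le4\pi .
\]
Hence there is a closed orbit on which $|\nabla w|>\Lambda^{-3}$ and whose period
is at most $10\pi$.

Put $g=\Lambda^{-c}$. Move this orbit along the field $\nabla w/|\nabla w|^2$,
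in both directions, until the minimum of $|\nabla w|$ on it first equals $g$.
This must happen, because $w$ is bounded. We obtain closed orbits $\gamma_E$ for
$E_-\le E\le E_+$. They satisfy $\min_{\gamma_E}|\nabla w|\ge g$, with equality
at $E_\pm$. The derivative of $|\nabla w|^2$ along our field is at most
$C\Lambda$ in modulus, so
\begin{equation}\label{gap}
 E_+-E_-\ge\Lambda^{-8}.
\end{equation}

Suppose that the conclusion of the lemma fails. Starting from the initial orbit,
we have $\Pi\le10\pi+1<40$ as long as $|\Pi'|\le1$. So $|\Pi'|$ never reaches
$1$, and
\begin{equation}\label{contra}
 \Pi\le40,\qquad|\Pi'|<1\qquad\text{on }[E_-,E_+].
\end{equation}

\smallskip
\emph{Step 2: slow points lie near non-degenerate critical points.} Call a
critical point of $w$ \emph{strong} if $|\det\Hess w|\ge10^{-5}$ there. We claim
the following.
\begin{equation}\label{claim}
 \begin{gathered}
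 \text{If $x\in\gamma_E$ and $|\nabla w(x)|\le\Lambda^{-6}$, then a strong}\\
 \text{critical point lies within distance $C\Lambda|\nabla w(x)|$ of $x$.}
 \end{gathered}
\end{equation}
In the equal-area azimuthal chart centered at $x$, Hamilton's equations read
\[
 \dot z=v+Bz+Y(z),
\]
where $|v|=|\nabla w(x)|>0$, $\operatorname{tr}B=0$, $\|B\|\le C\Lambda$,
$Y(0)=0$ and $\|dY(z)\|\le C\Lambda|z|$.

Suppose that $|\det B|\le10^{-4}$, and write $\det B=\eta^2$ with $\eta$ real or
imaginary. Then $\exp(tB)=\cos\eta t+\eta^{-1}(\sin\eta t)B$, with the obvious
meaning for $\eta=0$. Put $L_t=\int_0^t\exp(\tau B)\,d\tau$. For $0<t\le40$ we
obtain
\[
 \|\exp(tB)\|\le C\Lambda,\qquad \|L_t\|\le C\Lambda t,\qquad
 \det L_t=\frac{2-2\cos\eta t}{\eta^2}\ge\frac{t^2}2 .
\]
Hence $|L_tv|\ge t|v|/(C\Lambda)$. For the solution with $z(0)=0$, Duhamel's
formula and a continuity argument give $|z(t)|\le C\Lambda|v|$, and then
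\[
 |z(t)-L_tv|\le C\Lambda^4|v|^2t\le C\Lambda^{-2}|v|\,t .
\]
So $z(t)\ne0$ for $0<t\le40$, contrary to \eqref{contra}.

Thus $|\det B|>10^{-4}$ and $\|B^{-1}\|\le C\Lambda$. The map
$z\mapsto-B^{-1}(v+Y(z))$ is a contraction of a disc of radius $C\Lambda|v|$,
and its fixed point is a critical point of $w$. On this disc the determinant of
the Hessian varies by at most $C\Lambda^{-3}$. So the critical point is strong,
which proves \eqref{claim}.

\smallskip
\emph{Step 3: the derivative of the period.} Near each strong critical point
$x_i$ there are coordinates $(\xi,\zeta)$ in which
\[
 w-w(x_i)=\xi\zeta\qquad\text{or}\qquad w-w(x_i)=\pm(\xi^2+\zeta^2).
\]
They are defined on a disc of radius $\Lambda^{-C}$, and the chart and its
inverse have $C^3$-norm at most $\Lambda^C$. This follows from the usual proof
of Morse's lemma. Write $w-w(x_i)=\frac12z^{\mathsf T}H(z)z$ by Taylor's
formula, and note that $\|H(0)^{-1}\|\le C\Lambda$. Then use
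$z\mapsto(H(0)^{-1}H(z))^{1/2}z$, followed by a linear map.

After shrinking the radii, we have at most $\Lambda^C$ pairwise disjoint
coordinate discs $\Delta_i=\{\xi^2+\zeta^2\le r_0^2\}$, with
$r_0=\Lambda^{-C}$. Choose cut-off functions $\vartheta_i$ of $C^2$-norm at most
$\Lambda^C$, supported in the interior of $\Delta_i$ and equal to $1$ on the
concentric disc of radius $r_0/2$. Put $\vartheta_0=1-\sum_{i\ge1}\vartheta_i$.
If $dt=d\ell/|\nabla w|$, then
\[
 \Pi(E)=\sum_{i\ge0}\oint_{\gamma_E}\vartheta_i\,dt .
\]
By \eqref{claim}, $|\nabla w|\ge\Lambda^{-C}$ on the part of $\gamma_E$ that lies
in the support of $\vartheta_0$. Therefore
\begin{equation}\label{outer}
 \Bigl|\frac d{dE}\oint_{\gamma_E}\vartheta_0\,dt\Bigr|
 =\Bigl|\oint_{\gamma_E}
 \dv\Bigl(\vartheta_0\frac{\nabla w}{|\nabla w|^2}\Bigr)dt\Bigr|
 \le\Lambda^C .
\end{equation}

If $\gamma_E$ meets the disc of an extremum, it is a circle inside that disc.
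Suppose instead that it meets the disc of a saddle $x_i$, and put
$\epsilon_i=E-w(x_i)$. Then $\epsilon_i\ne0$, and $\gamma_E\cap\Delta_i$ consists
of one or both branches of $\xi\zeta=\epsilon_i$. Define $\varrho$ by
$\vartheta_i|\sigma|=\varrho\,|d\xi\wedge d\zeta|$, and extend it by zero. Then
$\varrho(0)\ge\Lambda^{-C}$ and $\|\varrho\|_{C^2}\le\Lambda^C$.

A branch in the first quadrant contributes
$\int_0^\infty\varrho(\xi,\epsilon_i/\xi)\,d\xi/\xi$ to the period. The
derivative of this contribution in $E$ is
\[
 \frac1{\epsilon_i}\int_0^\infty
 (\partial_\zeta\varrho)(\epsilon_i/\zeta,\zeta)\,d\zeta .
\]
If we replace the first argument by $0$, the integral becomes $-\varrho(0)$. The
error is at most
$\Lambda^C\int_0^1\min\{1,\epsilon_i/\zeta\}\,d\zeta\le2\Lambda^C\sqrt{\epsilon_i}$.
The other quadrants are treated by reflection. So each branch contributes to
$\Pi'(E)$ a term
\begin{equation}\label{branch}
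 -\frac{\varrho(0)}{\epsilon_i}\,(1+r_i),\qquad
 |r_i|\le\Lambda^C|\epsilon_i|^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: the family cannot end at a saddle.} Choose
$\epsilon_*=\Lambda^{-C}<\Lambda^{-8}$ such that $|r_i|\le1/2$ in \eqref{branch}
whenever $|\epsilon_i|\le\epsilon_*$. Take $E=E_+$. The orbit $\gamma_{E_+}$
contains a point where $|\nabla w|=g$. By \eqref{claim}, for large $c$ it meets
the disc of a strong critical point, say $x_1$, and
\[
 |\epsilon_1|=|E_+-w(x_1)|\le C\Lambda^3g^2\le\epsilon_* .
\]

Consider any disc $\Delta_i$ that meets $\gamma_{E_+}$ and has
$|\epsilon_i|\le\epsilon_*$. Then $\epsilon_i<0$. Otherwise $w(x_i)$ would lie
in $(E_-,E_+)$, by \eqref{gap}. As $E$ decreases to $w(x_i)$, the branch or the
circle that $\gamma_E$ follows in $\Delta_i$ would approach $x_i$. This is
impossible, since $|\nabla w|\ge g$ on every $\gamma_E$.

Suppose that $x_1$ is a saddle. Then $\gamma_{E_+}$ meets no disc of an
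extremum. All the terms \eqref{branch} with $|\epsilon_i|\le\epsilon_*$ are
positive, so they cannot cancel each other. The other terms, together with
\eqref{outer}, add up to at most $\Lambda^C$ in modulus. Hence
\[
 \Pi'(E_+)\ge\Lambda^{-C}g^{-2}-\Lambda^C=\Lambda^{2c-C}-\Lambda^C .
\]
For a sufficiently large absolute constant $c$ this contradicts \eqref{contra}.

So $x_1$ is an extremum, and it is a maximum because $\epsilon_1<0$. The same
argument applied to $-w$ shows that $\gamma_{E_-}$ is a small circle about a
non-degenerate minimum.

\smallskip
\emph{Step 5: the family cannot end at two extrema.} Extend the family $\gamma_E$
by the concentric circles inside $\gamma_{E_\pm}$, and add the two extrema. The
union is open and closed, so it is the whole sphere. Consequently all sublevel
and superlevel sets of $w$ are path connected.

Add a constant so that $w$ has range $[0,1]$, and let $n_+$ and $n_-$ be its
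maximum and minimum points. Since $w$ is almost even, there is a path from $n_+$
to $-n_+$ in $\{w\ge9/10\}$, and a path from $n_-$ to $-n_-$ in $\{w\le1/10\}$.
These paths project to non-contractible loops in $\R P^2$, and any two such loops
intersect. We obtain a point $n$ with $w(n)\ge9/10$ and $w(-n)\le1/10$. This
contradicts the hypothesis on $w$ and completes the proof.
\end{proof}

\end{document}
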